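\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathop{\mathbb E}}
\newcommand{\ent}{\mathbf H}
\newcommand{\MI}{\mathbf I}
\newcommand{\En}{\mathsf E}
\newcommand{\bX}{\mathbf X}
\newcommand{\sS}{\mathsf S}
\newcommand{\sF}{\mathsf F}
\newcommand{\cB}{\mathcal B}
\newcommand{\cG}{\mathcal G}
\newcommand{\Sample}{\mathsf{Sample}}
\newcommand{\Coin}{\mathsf{Coin}}
\newcommand{\poly}{\operatorname{poly}}

\title{The Freiman--Ruzsa theorem in almost polynomial time}
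\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Arunachalam, Dutt, Grewal, and Gupte recently turned the proof of Marton's conjecture into a polynomial-time algorithm over $\F_2^n$. We solve the corresponding problem over the integers, and in every finitely generated abelian group, in almost polynomial time. Let $A$ be a set of $n$-bit elements with $|A+A|\le K|A|$, and put $\lambda=\log\log K$. From samples and membership queries, our algorithm finds a proper coset progression of rank $O(\lambda\log K)$ and size at most $K^{O(\lambda^3)}|A|$ such that $K^{O(\lambda^3)}$ of its translates cover $A$. The running time is $K^{O(\lambda^6)}\poly(n)$. Earlier algorithms over $\Z$ take time at least linear in $|A|$. As an application, we obtain a quadratic Goldreich--Levin algorithm with almost polynomial bounds on every finite abelian group.
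\end{abstract}

\setcounter{tocdepth}{2}
{\small\tableofcontents}

\section{Introduction}

Freiman's theorem~\cite{Fre73}, extended to all abelian groups by Green and Ruzsa~\cite{GR07}, describes the finite sets $A$ whose sumset $A+A$ is not much larger than $A$. The model for such sets is a \emph{coset progression}
\[
P=H+\{a_1v_1+\dots+a_kv_k:\ a_i\in\Z,\ |a_i|\le N_i\},
\]
where $H$ is a finite subgroup. The number $k$ is the \emph{rank}, and $P$ is \emph{proper} if $|P|=|H|\prod_i(2N_i+1)$. In $\Z$ this is a generalized arithmetic progression. In a \emph{convex} coset progression, the coefficient vector ranges over a symmetric convex body instead of a box.

The quantitative theory was developed by Ruzsa~\cite{Ruz94}, Chang~\cite{Cha02}, and Sanders~\cite{San12,San13}, among others. After Gowers, Green, Manners, and Tao~\cite{GGMT25} obtained polynomial bounds over $\F_2^n$ by an entropy argument, Raghavan adapted their method to arbitrary groups.

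\begin{theorem}[Raghavan~\cite{Rag25}]\label{thm:rag}
Let $K\ge16$ and $\lambda=\log\log K$. A finite subset $A$ of an abelian group with $|A+A|\le K|A|$ is covered by $K^{O(\lambda)}$ translates of a convex coset progression of rank $O(\lambda\log K)$ and size at most $K^{O(\lambda)}|A|$.
\end{theorem}

If the elements of $A$ have $n$ bits, then $A$ may have size exponential in $n$, while the progression has a short description. Over $\F_2^n$, where the progression is a subspace, Arunachalam, Dutt, Grewal, and Gupte~\cite{ADGG26} find it in time $\poly(n,K)$ from uniform samples and membership queries. Their algorithm relies on characteristic two to reach a subgroup and on linear algebra to output it. Neither is available in Freiman's original setting.

\begin{center}
\emph{Can the progression that covers a set of integers with small doubling be found\\ in time polynomial in $n$, with bounds close to the best existential ones?}
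\end{center}

\subsection{Main result}

We show that it can, in any group $G=\Z^s\times\Z/m_1\Z\times\dots\times\Z/m_{s'}\Z$. Throughout, $n$ bounds the bit length of the description of $G$ and of each element of $A$. It is enough to assume that the additive energy
\[
\En(A)=\#\{(a_1,a_2,a_3,a_4)\in A^4:a_1+a_2=a_3+a_4\}
\]
is large. By Cauchy--Schwarz, $|A+A|\le K|A|$ implies $\En(A)\ge|A|^3/K$.

\begin{theorem}[Algorithmic Freiman--Ruzsa]\label{thm:main}
Let $K\ge16$ and $\lambda=\log\log K$, and let $A\subseteq G$ be nonempty with $\En(A)\ge|A|^3/K$. There is a randomized algorithm which, given $K$, $n$, uniform samples from $A$ and a membership oracle for $A$, runs in time $K^{O(\lambda^6)}\poly(n)$ and with probability at least $9/10$ outputs a proper coset progression $P$ such that
\begin{enumerate}
\item $P$ has rank $O(\lambda\log K)$ and $|P|\le K^{O(\lambda^3)}|A|$;
\item some translate of $P$ contains at least $K^{-O(\lambda^3)}|A|$ elements of $A$;
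\item if $|A+A|\le K|A|$, then $A$ is covered by $K^{O(\lambda^3)}$ translates of $P$.
\end{enumerate}
The output consists of generators of $H$, the elements $v_i$, and the lengths $N_i$.
\end{theorem}

The rank matches Theorem~\ref{thm:rag}, and the exponents for size and covering are larger by a factor $\lambda^2$. The time, size, and covering factors are all at most $\exp(\log^{1+o(1)}K)$. We do not reach polynomial dependence on $K$. Polynomial bounds throughout are the subject of the polynomial Freiman--Ruzsa conjecture over $\Z$, which is open.

\paragraph{Prior work.}
Randolph and W\k{e}grzycki~\cite{RW24} made Freiman's theorem constructive for sets of integers given as lists. Their algorithm uses Ruzsa modelling and a fast Fourier transform. It takes time $\widetilde O_K(|A|)$ and returns a single progression of rank $O_K(1)$ containing $A$. Jin and Mao~\cite{JM26} gave a deterministic version, and these algorithms are used in recent work on Subset Sum~\cite{JM26,CMZ26}. Fischer, Polak, and Schmidt~\cite{FPS26} work with a variant whose rank may grow with $\log|A|$. The oracle algorithms we know of are for $\F_2^n$: those of Castro-Silva, Bri\"et, Arunachalam, Dutt, and Gur~\cite{CBADG26}, exponential in $K$, and that of~\cite{ADGG26}, which remains stronger than ours in that group.

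\paragraph{Our approach.}
The central idea comes from~\cite{ADGG26}. An entropic proof can be executed without computing any entropy: one represents each distribution by a sampler and a coin, guesses a path in a shallow tree of sums and fibers, and buckets along the way to keep rejection sampling affordable. We add two ingredients. The first is a descent that reaches the polynomial growth condition of Sanders and Raghavan in $O(\lambda^3)$ steps, in any abelian group. The second recovers the generators of a progression from an approximate norm, by repeated doubling and lattice reduction. We use neither Theorem~\ref{thm:rag} nor the theorem of~\cite{GGMT25} as a black box.

\subsection{Applications}

\subsubsection{Quadratic Goldreich--Levin}

Quadratic Goldreich--Levin algorithms find a quadratic phase that correlates with a function of large Gowers $U^3$ norm. They were introduced over $\F_2^n$ by Tulsiani and Wolf~\cite{TW14}, who also raised the extension to cyclic groups, and were improved in~\cite{BRTW14,BC26,ADGG26}. On a general finite abelian group the phase is only defined locally~\cite{GT08,JT23}, and the spectral algorithms of Candela, Gonz\'alez-S\'anchez, and Szegedy~\cite{CGS25} work with $|G|\times|G|$ matrices.

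Write $e(\theta)=e^{2\pi i\theta}$. A \emph{quadratic phase} on a proper coset progression is the restriction of a map $H\times\Z^k\to\R/\Z$ whose third differences vanish.

\begin{theorem}[Quadratic Goldreich--Levin]\label{thm:qgl}
Let $G$ be finite, $0<\varepsilon\le1/16$ and $\lambda=\log\log(1/\varepsilon)$. Suppose $f\colon G\to\mathbb C$ satisfies $|f|\le1$ and $\|f\|_{U^3}\ge\varepsilon$. There is an algorithm which, given $\varepsilon$ and query access to $f$, runs in time $\varepsilon^{-O(\lambda^6)}\poly(\log|G|)$ and with probability at least $2/3$ outputs a proper coset progression $P\subseteq G$, a point $y\in G$ and an explicit quadratic phase $q$ on $P$ with
\[
\operatorname{rank}P=O\bigl(\lambda^3\log(1/\varepsilon)\bigr),\qquad |P|\ge\varepsilon^{O(\lambda^4)}|G|,\qquad \Bigl|\E_{x\in P}f(y+x)e(-q(x))\Bigr|\ge\varepsilon^{O(\lambda^3)}.
\]
\end{theorem}

Raghavan~\cite{Rag25} sketches an existential theorem with bounds of this type for groups of odd order.

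\subsubsection{Sets given explicitly}

If $A$ is given as a list, the translates can be found as well.

\begin{corollary}\label{cor:list}
Given a list $A\subseteq\Z$ with $|A+A|\le K|A|$, one can find, with probability at least $9/10$ and in time $|A|\,K^{O(\lambda^6)}\poly(n)$, a progression $P$ as in Theorem~\ref{thm:main} and a set $T$ of size $K^{O(\lambda^3)}$ with $A\subseteq T+P+P$.
\end{corollary}

\section{Technical overview}

\subsection{The existential argument}

Let $X_1,X_2$ be independent copies of a random variable $X$. The argument of~\cite{GGMT25} compares $X$ with the \emph{sum} $X_1+X_2$ and with the \emph{fibers} $(X_1\mid X_1+X_2=w)$. In characteristic two, combinations of these operations drive the entropic doubling $\ent(X_1+X_2)-\ent(X)$ to zero. Over $\Z$ they cannot, since a $k$-dimensional box has doubling of order $k$ and no subgroup is nearby.

Raghavan aims instead for \emph{polynomial growth}: the sum of $N$ copies of $X$ should have entropy at most $\ent(X)+O(\log K\log N)$, for some $N=\log^{O(1)}K$. A Fourier argument of Sanders then produces a Bohr set, and from it a progression.

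Both halves resist a direct implementation. Each of Raghavan's improvement steps is only guaranteed to gain a $1/\log^{O(1)}K$ fraction of his potential, and the costs of nested rejection samplers multiply. The Bohr set is defined by a family of characters that is too large to list.

\subsection{Our algorithmic approach}

\paragraph{Growth is a supermartingale.}
Let $g(k)$ be the entropy gained by adding $k$ independent copies. If fiber labels are kept random, and each copy receives its own label, then for \emph{every} $k$ the average of $g(k)$ over the sum and the fiber is at most its current value. The martingale is of the kind used in channel polarization~\cite{Ari09}. If growth up to scale $2^J$ is not yet polynomial, then the two children differ by a $1/J$ fraction in a suitable sum of values of $g$. The logarithm of this sum then drops by $\Omega(1/J^2)$ on average. Hence some path of length $O(J^3)$ reaches polynomial growth, and for $J=O(\lambda)$ we can afford to guess it.

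\paragraph{Access with random labels.}
Since each copy has its own labels, a node at depth $t$ involves about $2^t$ of them, and we cannot hope that all are cheap. We therefore give each sampler a fixed budget and discard a label if a trial run fails. Discarding a $\zeta$ fraction of the labels increases $g$ only by a factor $1+O(\zeta)$.

\paragraph{From growth to a gauge.}
H\"older's inequality lets us fix a single label at the end. We then measure $x\in G$ by how far translation by $x$ moves the $N$-fold sum in $\ell^2$. This defines a subadditive function $\nu$ that we can estimate. Its balls of radius $1/2$ and of radius $1/\log^{O(1)}K$ are both comparable to $A$, and this can be verified by sampling.

\paragraph{Coordinates by repeated doubling.}
We maintain a short list $t_1,\dots,t_r$. Given a point $x$ with $\nu(x)$ small, we double it, subtract a signed sum of the $t_i$ to make it small again, and repeat. The signs are binary digits of a vector $\psi(x)\in\R^r$. Every character that defines the Bohr set is, to exponential accuracy, a linear function of $\psi(x)$. The characters themselves appear only in the analysis.

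\paragraph{Reducing the rank.}
Polynomially many samples and their coordinates define a convex progression of large rank. It lies in the Bohr set and captures a large part of $A$. After LLL reduction, all but $2r+1$ basis vectors are so short that they generate a subgroup inside the Bohr set. Passing to the quotient gives the required rank.

\section{Preliminaries}

\paragraph{Notation and parameters.}
Logarithms and entropies are natural. We write $U_A$ for a uniform element of $A$, and $\|\theta\|_{\R/\Z}$ for the distance to the nearest integer. Fix a large absolute constant $C_0$, and then a constant $d_*$ that is large in terms of $C_0$. Put
\begin{equation}\label{eq:params}
d=\max\{d_*,\lceil6\log 2K\rceil\},\quad J=\lceil20\log_2d\rceil,\quad D=C_0dJ,\quad L=C_0dJ^3,\quad\delta=D^{-4}.
\end{equation}
Thus $d=O(\log K)$, $J=O(\lambda)$ and $D\le d^2$. A subroutine with an expected time bound is stopped at a large multiple of that bound, and a stop counts as an error.

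\subsection{Information theory}

Besides the chain rule and submodularity, we use three facts. A discrete variable satisfies $\sum_xp_X(x)^2\ge e^{-\ent(X)}$. A nonnegative integer variable of mean $\mu$ has entropy at most $1+\log(1+\mu)$. For independent $X,Y,W$, the Kaimanovich--Vershik inequality~\cite{KV83} states that
\begin{equation}\label{eq:KV}
0\le\ent(X+Y+W)-\ent(X+Y)\le\ent(Y+W)-\ent(Y).
\end{equation}

\subsection{Lattices}

Kernels and cyclic decompositions of explicitly given abelian groups are computable in polynomial time~\cite{KB79}. Let $\|\cdot\|$ be a Euclidean norm on $\R^k$ with a rational Gram matrix, and let $\det$ be the covolume of $\Z^k$ in this norm. The LLL algorithm~\cite{LLL82} finds, in polynomial time, a basis with $\prod_i\|b_i\|\le2^{k^2}\det$. Kannan's algorithm~\cite{Kan87} finds a Korkine--Zolotarev basis in time $k^{O(k)}$ times a polynomial. Its first vector is a shortest nonzero vector, and $\prod_i\|b_i\|\le k^{O(k)}\det$~\cite{LLS90}.

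\begin{lemma}\label{lem:box}
In time $k^{O(k)}$ times a polynomial, one can find a basis $b_1,\dots,b_k$ of $\Z^k$ and a box $Q=\{\sum_ia_ib_i:|a_i|\le N_i\}$ inside the unit ball such that, for each $\rho\ge1$, the lattice points of norm at most $\rho$ are covered by $(2\rho k)^{O(k)}$ translates of $Q$.
\end{lemma}

\begin{proof}
Take a Korkine--Zolotarev basis and $N_i=\lfloor1/(k\|b_i\|)\rfloor$. The box $Q_0$ with lengths $\lfloor N_i/2\rfloor$ satisfies $Q_0-Q_0\subseteq Q$ and $|Q_0|\ge\prod_i\frac13(1+1/(k\|b_i\|))$. Let $b_i^*$ be the Gram--Schmidt vectors. The number of lattice points of norm at most $\rho+1$ is at most
\[
\prod_i\Bigl(1+\frac{2\rho+2}{\|b_i^*\|}\Bigr)\le\prod_i\frac{\|b_i\|}{\|b_i^*\|}\prod_i\Bigl(1+\frac{2\rho+2}{\|b_i\|}\Bigr)\le(2\rho k)^{O(k)}|Q_0|.
\]
Take a maximal family of disjoint translates of $Q_0$ centered at lattice points of norm at most $\rho$. The corresponding translates of $Q$ form the required cover.
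\end{proof}

\subsection{Fourier analysis}

The dual $\widehat G$ consists of the homomorphisms $\xi\colon G\to\R/\Z$ and carries Haar probability measure. For a probability distribution $p$ we put $\widehat p(\xi)=\sum_xp(x)e(-\xi(x))$, so that $\int|\widehat p|^2=\sum_xp(x)^2$. For a bounded function on a finite group we use averages in place of sums. The next fact is needed only in Section~\ref{sec:qgl}. It follows by estimating the coefficients in the list returned by the algorithm of Akavia, Goldwasser, and Safra~\cite{AGS03}; see also~\cite{GLS16}.

\begin{fact}\label{fact:sft}
Given query access to a $1$-bounded function $g$ on an explicit finite abelian group $F$, one can do the following in time $\poly(\log|F|,1/\tau,\log(1/\eta))$ with error probability $\eta$: either output $\xi$ with $|\widehat g(\xi)|\ge\tau/2$, or correctly report that $\max|\widehat g|<\tau$.
\end{fact}

\section{Traversing the tree of sums and fibers}\label{sec:tree}

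\begin{definition}
A \emph{gauge} is a function $\nu\colon G\to[0,1]$ with $\nu(0)=0$, $\nu(-x)=\nu(x)$ and $\nu(x+y)\le\nu(x)+\nu(y)$. We write $B(\rho)=\{x:\nu(x)\le\rho\}$. An \emph{oracle} for $\nu$ estimates $\nu(x)$ to within $\delta/4$, with a prescribed error probability.
\end{definition}

This section proves the following theorem.

\begin{theorem}\label{thm:gauge}
Suppose $\En(A)\ge|A|^3/K$. In time $e^{O(dJ^6)}\poly(n)$, with probability at least $0.98$, one can find $a_0\in A$ and an oracle for a gauge such that
\begin{equation}\label{eq:fit}
|B(1/2)|\le e^D|B(\delta)|,\qquad|B(1/2)|\le e^L|A|,\qquad|A\cap(a_0+B(\delta))|\ge e^{-L}|A|.
\end{equation}
An oracle call with error probability $\eta$ takes time $e^{O(dJ^6)}$ times a polynomial in $n$, $\log(1/\eta)$ and the length of the query.
\end{theorem}

\subsection{The two operations}

We start at a fiber $A_w=A\cap(w-A)$. Call $w$ \emph{good} if $|A_w|\ge|A|/2K$ and $\ent(U+U')-\ent(U)\le d$, where $U,U'$ are independent and uniform on $A_w$. The next lemma is a case of the entropic Balog--Szemer\'edi--Gowers lemma~\cite{Tao10,GGMT25}.

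\begin{lemma}\label{lem:root}
The sum of two independent samples from $A$ is good with probability at least $1/4K$.
\end{lemma}

\begin{proof}
Call $w$ popular if $|A_w|\ge|A|/2K$. Unpopular values contribute at most $|A|^3/2K$ to $\En(A)=\sum_w|A_w|^2$. So at least $|A|^2/2K$ pairs in $A^2$ have a popular sum. Let $(X,Y)$ be a uniform such pair, put $W=X+Y$, and let $(X',Y')$ be a conditionally independent copy given $W$. For $T=X-Y'=X'-Y$, submodularity gives
\[
\ent(T)+\ent(X,Y,X')\le\ent(T,X)+\ent(T,Y)=\ent(X,Y')+\ent(X',Y)\le4\log|A|.
\]
We have $X+X'=T+W$ and $\ent(X,Y,X')=\ent(X,Y)+\ent(X\mid W)$. Therefore
\[
\ent(X+X'\mid W)-\ent(X\mid W)\le4\log|A|-\ent(X,Y)-2\ent(X\mid W)\le3\log2K.
\]
Given $W=w$, the variables $X,X'$ are independent and uniform on $A_w$. By Markov's inequality, $W$ is good with probability at least $1/2$.
\end{proof}

For the analysis, fix a good $w$, and let $U$ be uniform on $A_w$ and independent of everything else. A \emph{family} is a pair $\bX=(Z,X)$, where $Z$ is a discrete random \emph{label} and $X$ takes values in a finite subset of $G$. We write $X_z$ for $X$ conditioned on $Z=z$. For independent copies $(Z_i,X_i)$ of $\bX$, put
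\begin{gather*}
h(k)=\ent(X_1+\dots+X_k\mid Z_1,\dots,Z_k),\qquad g(k)=h(k)-h(1),\\
v=\bigl[\ent(X+U\mid Z)-\ent(X\mid Z)\bigr]+\bigl[\ent(X+U\mid Z)-\ent(U)\bigr].
\end{gather*}
By \eqref{eq:KV}, $g$ is nondecreasing and concave with $g(1)=0$, and both brackets are nonnegative for each value of the label. The \emph{sum} and \emph{fiber} of $\bX$ are the families
\[
\sS\bX=\bigl((Z_1,Z_2),\,X_1+X_2\bigr),\qquad\sF\bX=\bigl((Z_1,Z_2,X_1+X_2),\,X_1\bigr).
\]

\begin{lemma}\label{lem:ops}
Let $\bX$ be a family and $k\ge1$.
\begin{enumerate}
\item[(a)] $g_{\sS}(k)=g(2k)-g(2)$ and $g_{\sF}(k)\le2g(k)-g_{\sS}(k)$. Also $v_{\sS},v_{\sF}\le v+g(2)$.
\item[(b)] Adding a variable $\tau$ to the label increases $g(k)$ and $v$ by at most $\MI(X:\tau\mid Z)$.
\item[(c)] Conditioning on an event of probability at least $1-\zeta$ that is independent of $X$ given $Z$ multiplies $g(k)$ by at most $(1-\zeta)^{-2}$ and $v$ by at most $(1-\zeta)^{-1}$.
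\end{enumerate}
\end{lemma}

\begin{proof}
(a) Clearly $h_{\sS}(k)=h(2k)$ and $h_{\sF}(1)=2h(1)-h(2)$. Condition throughout on the labels of $2k$ copies $X_1,X_1',\dots,X_k,X_k'$. Then
\[
h_{\sF}(k)=\ent\Bigl(\sum_iX_i\Bigm|(X_i+X_i')_{i\le k}\Bigr)\le\ent\Bigl(\sum_iX_i\Bigm|\sum_iX_i+\sum_iX_i'\Bigr)=2h(k)-h(2k).
\]
This gives the claims about $g$. Under $\sS$, \eqref{eq:KV} shows that the first bracket of $v$ does not increase and that the second increases by at most $g(2)$. Under $\sF$, the term $\ent(X+U\mid Z)$ does not increase, and $\ent(X\mid Z)$ drops by exactly $g(2)$.

(b) No conditional entropy increases, and $h(1)$ drops by exactly $\MI(X:\tau\mid Z)$.

(c) The bound on $v$ follows from nonnegativity. For $k\ge2$, write
\[
g(k)=\E\bigl[\ent(X_{Z_1}+\dots+X_{Z_k})-\ent(X_{Z_1})\bigr],
\]
where the integrand is nonnegative. Restrict to the case that the event holds for the first copy, and delete every other summand for which it fails. Neither step increases the expectation. If $\kappa$ other summands remain and $g'$ refers to the conditioned family, concavity gives
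\[
g(k)\ge(1-\zeta)\E g'(1+\kappa)\ge(1-\zeta)\frac{\E\kappa}{k-1}\,g'(k)\ge(1-\zeta)^2g'(k).\qedhere
\]
\end{proof}

\subsection{Algorithmic access to families}

We use the representation of~\cite{ADGG26}, except that samplers may fail. This gives every procedure a worst-case time bound.

\begin{definition}
\emph{Access} to a variable $X$ with law $p$ is a pair of procedures with
\[
\Pr[\Sample=x]=\alpha\,p(x),\qquad\Pr[\Coin(x)=1]=u(x)=Vp(x)\qquad(x\in G).
\]
The sampler otherwise returns $\bot$. The numbers $\alpha,V>0$ need not be known. The \emph{slack} is
\[
\Delta=\ent(X)-\log V=\E\log(1/u(X))\ge0.
\]
\emph{Access} to a family is a \emph{generator} that returns a label $z$ with the law of $Z$, access to $X_z$, and one sample from $X_z$. The family is \emph{regular} if $\E\Delta\le5$ and $\E\log(1/\alpha)\le1$, the expectations being over the label.
\end{definition}

The \emph{root} family has $X$ uniform on $A_w$ and a constant label. Its coin is the membership test for $A_w$, so $\Delta=0$. Its sampler draws up to $\lceil2K\rceil$ samples from $A$ and returns the first that lies in $A_w$. Its generator repeats the sampler until it succeeds. For good $w$ the root is regular, with $g(2)\le d$ and $v\le2d$.

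\begin{lemma}\label{lem:access}
Access to $\bX$ yields access to $\sS\bX$ and $\sF\bX$. Each new procedure, including the generator, makes two calls to the old ones. If $\bX$ is regular, then both new families have $\E\Delta$ and $\E\log(1/\alpha)$ at most $g(2)+10$.
\end{lemma}

\begin{proof}
Run the generator twice, obtaining labels $z_1,z_2$ and samples $x_1,x_2$. Subscripts refer to the two labels, and $p_+=p_1*p_2$.

For the sum, return the sample $x_1+x_2$. The sampler adds the outputs of the two samplers, so $\alpha=\alpha_1\alpha_2$. On input $x$, the coin draws $x'$ from $\Sample_1$ and returns $\Coin_2(x-x')$, rejecting on $\bot$. Hence $V=\alpha_1V_2$. The mean slack is
\[
h(2)-\E\log V_2+\E\log(1/\alpha_1)\le g(2)+6.
\]

For the fiber, append $y=x_1+x_2$ to the label and return the sample $x_1$. The new law is $p_1(x)p_2(y-x)/p_+(y)$. The sampler draws $x$ from $\Sample_1$ and keeps it if $\Coin_2(y-x)=1$, so $\alpha=\alpha_1V_2p_+(y)$. The coin is $\Coin_1(x)\wedge\Coin_2(y-x)$, so $V=V_1V_2p_+(y)$. Since $\E\log(1/p_+(y))=h(2)$, we get $\E\log(1/\alpha)\le g(2)+6$. The mean slack is $h_{\sF}(1)+h(2)-\E\log(V_1V_2)\le10$.
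\end{proof}

\subsection{Bucketing and discarding labels}

Put $\zeta=1/(1000J^3)$, $R=\lceil e^{30d/\zeta}\rceil$ and $b=1+\log(1+12d)$. As in~\cite{ADGG26}, we reset the slack by conditioning on the waiting time of the coin.

\begin{lemma}\label{lem:bucket}
Suppose a family has $\E\Delta\le8d$ and $\E\log(1/\alpha)\le8d$. Then we can construct access to a regular family with
\[
g^*(k)\le(1-\zeta)^{-2}(g(k)+b),\qquad v^*\le(1-\zeta)^{-1}(v+b).
\]
The new samplers and coins make $O(R^2)$ calls to the old ones. The new generator makes at most $2$ attempts in expectation, each using one old generator call and $O(R^2)$ other calls.
\end{lemma}

\begin{proof}
Toss $\Coin(X)$ until it first accepts, at time $\tau$, and add $\tau$ to the label. Given $X=x$, the time $\tau$ is geometric with parameter $u=u(x)$. So the law of $X$ given the label and $\tau=m$ is proportional to $u^2(1-u)^{m-1}$.

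\emph{Information.} Jensen's inequality gives $\E\log\tau\le\E\Delta\le8d$. Hence $\lfloor\log_2\tau\rfloor$ has mean at most $12d$ and entropy at most $b$, and
\begin{equation}\label{eq:tau}
\ent(\tau\mid Z)\le b+\E\log\tau.
\end{equation}
No atom of a geometric law exceeds its parameter, so $\ent(\tau\mid X,Z)\ge\E\Delta\ge\E\log\tau$. Thus $\MI(X:\tau\mid Z)\le b$.

\emph{The coin.} For $\tau=m$, toss the old coin $m+1$ times and accept if exactly two tosses accept. This happens with probability $\binom{m+1}2u^2(1-u)^{m-1}$, which is proportional to the new law. The new mean slack is at most
\[
\log2+2\,\E\log\frac1{\tau u}+\E\Bigl[(\tau-1)\log\frac1{1-u}\Bigr]\le\log2+2+1<4.
\]
The middle term is bounded using $\Pr[\tau u\le s]\le s$. The last is bounded using $\E[\tau-1\mid u]=(1-u)/u$, and is zero when $u=1$.

\emph{The sampler.} One trial draws $x$ from the old sampler, tosses $m$ coins at $x$, and keeps $x$ if exactly one accepts. A kept point has the new law. A trial succeeds with probability $\alpha'=\alpha\,m\Pr[\tau=m\mid Z]$, and \eqref{eq:tau} gives $\E\log(1/\alpha')\le8d+b\le9d$. The new sampler makes up to $R$ trials. Let $\alpha^*$ be its success probability.

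\emph{Discarding.} An attempt of the generator obtains a label and a sample from the old generator, and determines $\tau$ from this sample, giving up if $\tau>R$. It then runs the new sampler once and gives up on $\bot$. Otherwise it returns the label with this fresh sample. By Markov's inequality, an attempt fails with probability at most
\[
\Pr[\tau>R]+\Pr[\alpha'<R^{-1/2}]+e^{-\sqrt R}\le\frac{8d+18d}{\log R}+e^{-\sqrt R}\le\zeta.
\]
Given the label, success is independent of $X$. So Lemma~\ref{lem:ops}(b,c) gives the bounds on $g^*$ and $v^*$. After conditioning on success, the mean slack is at most $4/(1-\zeta)\le5$. The mean of $\log(1/\alpha^*)$ is at most $\E[\alpha^*\log(1/\alpha^*)]/(1-\zeta)\le1$.
\end{proof}

The procedures in Lemmas~\ref{lem:access} and~\ref{lem:bucket} give valid access for every label that is returned, whether or not the hypotheses on means hold. Their worst-case costs also hold unconditionally. Only regularity, the bounds on $g^*$ and $v^*$, and the generator's running time use the hypotheses.

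\subsection{A short path to polynomial growth}

A \emph{step} applies $\sS$ or $\sF$ and then the construction of Lemma~\ref{lem:bucket}. Put $N=2^{J+1}$ and $t=128J^3$.

\begin{lemma}\label{lem:path}
If $w$ is good, some sequence of at most $t$ steps leads from the root to a regular family with $g(N)\le20Jd$ and $v=O(J^3d)$. Along this sequence, the generator takes expected time $e^{O(dJ^6)}\poly(n)$.
\end{lemma}

\begin{proof}
Define
\[
\Phi=\sum_{j=1}^Jg(2^j),\qquad\Psi=\log\Bigl(1+\frac\Phi{Jd}\Bigr)+J\log\Bigl(1+\frac{g(2)}d\Bigr)\ge0.
\]
At the root, concavity gives $\Phi\le2^{J+1}d$, so $\Psi\le2J$. Consider any regular family with $\Psi\le2J$ and $g(N)>20Jd$. We show that some step lowers $\Psi$ by at least $1/64J^2$.

The bound on $\Psi$ gives $g(2)\le(e^2-1)d\le7d$. By Lemma~\ref{lem:ops}(a), $\Phi_{\sS}=\Phi+\kappa$ and $\Phi_{\sF}\le\Phi-\kappa$, where the sum telescopes to
\[
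\kappa=g(N)-(J+1)g(2)\ge g(N)/2.
\]
Since $\Phi+Jd\le2Jg(N)$, we have $\kappa/(\Phi+Jd)\ge1/4J$. Averaged over $\sS$ and $\sF$, the first term of $\Psi$ therefore changes by at most
\[
\tfrac12\log\bigl(1-1/16J^2\bigr)\le-1/32J^2.
\]
The second term does not increase on average, by concavity of the logarithm and $g_{\sS}(2)+g_{\sF}(2)\le2g(2)$. So one of the two operations lowers $\Psi$ by at least $1/32J^2$.

By Lemma~\ref{lem:access}, the resulting family satisfies the hypotheses of Lemma~\ref{lem:bucket}. That lemma restores regularity and raises $\Psi$ by at most $(J+1)(3\zeta+b/d)\le1/64J^2$, as $d$ is large.

Thus $g(N)\le20Jd$ after at most $128J^3$ steps. Each step replaces $v$ by at most $(v+8d)/(1-\zeta)$, and $t\zeta<1$, so $v=O(J^3d)$ at the end. Each step multiplies the costs by $O(R^2)$, and $t\log R=O(dJ^6)$.
\end{proof}

\subsection{From growth to a gauge}

Suppose we have access to a single variable $X$. Let $Y,Y'$ be independent sums of $N$ copies of $X$, and define
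\[
c(x)=V\Pr[Y-Y'=x],\qquad\nu(x)=\sqrt{1-\frac{c(x)}{c(0)}}=\frac{\|p_Y-p_Y(\cdot+x)\|_2}{\sqrt2\,\|p_Y\|_2}.
\]
The last expression shows that $\nu$ is a gauge. We can toss a coin of bias $c(x)$: sample all but the first of the $2N$ terms of $Y-Y'$, subtract their signed sum from $x$, and apply $\Coin$. Each sample needs $1/\alpha$ sampler calls in expectation. So if $\alpha,c(0)\ge e^{-D/3}$, we have an oracle for $\nu$ that makes $e^{O(D)}\log(1/\eta)$ calls.

Let $X'$ be an independent copy of $X$. We call $(X,x_0,a_0)$ \emph{$(\rho,\kappa)$-certified} if
\begin{align*}
\alpha,\quad c(0),\quad\Pr[\nu(X-x_0)\le\rho]\quad&\text{are all at least }\kappa e^{-D/3},\\
\Pr[X-X'+U_A\in A],\quad\Pr[\nu(U_A-a_0)\le\rho]\quad&\text{are both at least }\kappa e^{-L/3}.
\end{align*}

\begin{claim}\label{clm:sound}
A $(\delta,1)$-certified triple satisfies \eqref{eq:fit}.
\end{claim}

\begin{proof}
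We have $\sum_xc(x)=V$, and $c\ge\frac34c(0)$ on $B(1/2)$. So $|B(1/2)|\le2e^{D/3}V$. Every atom of $X$ is at most $1/V$. Hence $|B(\delta)|\ge e^{-D/3}V$, and $e^{-L/3}\le\Pr[X-X'+U_A\in A]\le|A|/V$. This gives the first two inequalities. The third is part of the definition.
\end{proof}

\begin{claim}\label{clm:complete}
Draw a label $z$ from the family of Lemma~\ref{lem:path}, a sample $x_0$ from $X_z$, and $a_0$ from $A$. With probability at least $e^{-L/2}$, the triple $(X_z,x_0,a_0)$ is $(\delta/2,2)$-certified.
\end{claim}

\begin{proof}
Put $I_k(z)=\int|\widehat{p_z}|^{2k}$, so that $c_z(0)=V_zI_N(z)\le1$. For any labels $z_1,\dots,z_N$, H\"older's inequality gives
\[
e^{-\ent(X_{z_1}+\dots+X_{z_N})}\le\int\prod_i|\widehat{p_{z_i}}|^2\le\prod_iI_N(z_i)^{1/N}.
\]
Taking logarithms and averaging, $\E\log(1/c_Z(0))\le g(N)+\E\Delta\le20Jd+5$. Next put
\[
\sigma_z=\bigl[\ent(X_z+U)-\log V_z\bigr]+\bigl[\ent(X_z+U)-\log|A_w|\bigr].
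\]
Both brackets are nonnegative, and $\E\sigma_Z\le v+5$. By Markov's inequality, with probability at least $1/2$ the label satisfies
\[
\alpha\ge e^{-6},\qquad\log(1/c(0))=O(Jd),\qquad\sigma=O(J^3d),
\]
with constants independent of $C_0$. Fix such a label and drop it from the notation. The first two certification bounds hold because $C_0$ is large. So does the fourth, since
\[
\Pr[X-X'+U_A\in A]\ge\frac{|A_w|}{2K}\Pr[X+U=X'+U']\ge\frac{e^{-\sigma}}{2K}.
\]

The sequence $I_k$ is log-convex, and $I_1\le1/V$. Therefore $I_{N+1}/I_N\ge(I_N/I_1)^{1/(N-1)}\ge c(0)^{1/(N-1)}$, and
\[
\E\,\nu(X-X')^2=1-\frac{I_{N+1}}{I_N}\le\frac{\log(1/c(0))}{N-1}\le\frac{\delta^2}{128}.
\]
Here we used $N\ge d^{20}$ and $\delta\ge d^{-8}$. With probability at least $1/2$ over $x_0$, the set $T=x_0+B(\delta/4)$ thus has $\Pr[X\in T]\ge3/4$. This gives the third bound.

For the fifth, let $W=\{y:V\Pr[X+U=y]\ge e^{-4\sigma}\}$, so that $|W|\le e^{4\sigma}V$. The variable $-\log(Vp_{X+U}(X+U))$ is nonnegative and has mean at most $\sigma$. Hence $\Pr[X+U\in W]\ge3/4$, and $\Pr[X\in T,\ X+U\in W]\ge1/2$. By Cauchy--Schwarz,
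\[
\frac1{4|W|}\le\Pr[X+U=X'+U',\ X,X'\in T]\le\frac{\Pr[\nu(U-U')\le\delta/2]}V.
\]
The second inequality holds because the event forces $U-U'=X'-X\in B(\delta/2)$, and no atom of $X'-X$ exceeds $1/V$. It follows that two samples from $A$ differ by an element of $B(\delta/2)$ with probability at least $\eta=e^{-4\sigma}/16K^2$. So with probability at least $\eta/2$ over $a_0$, we have $\Pr[\nu(U_A-a_0)\le\delta/2]\ge\eta/2$. Since $\eta\ge e^{-O(J^3d)}$ and $C_0$ is large, the claim follows.
\end{proof}

\subsection{Putting everything together}

\begin{proof}[Proof of Theorem~\ref{thm:gauge}]
One trial runs as follows.
\begin{enumerate}
\item Let $w$ be the sum of two samples from $A$. Choose a length in $\{0,\dots,t\}$ and a word of that length in $\sS,\sF$, uniformly at random.
\item Run the corresponding generator, stopping it at $e^L$ times the bound in Lemma~\ref{lem:path}. It returns access to some $X$ and a sample $x_0$. Draw $a_0$ from $A$.
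\item Estimate the five certification quantities in the order listed, rejecting as soon as one is too small. For events involving $\nu$, count the samples whose estimate is at most $3\delta/4$.
\end{enumerate}
By Chernoff's bound, the last step can be made to accept $(\delta/2,2)$-certified triples and reject those that are not $(\delta,1)$-certified, with error $e^{-3L}$ and $e^{O(L)}$ calls. By Lemmas~\ref{lem:root} and~\ref{lem:path} and Claim~\ref{clm:complete}, a trial produces a $(\delta/2,2)$-certified triple with probability at least
\[
\frac1{4K}\cdot\frac{2^{-t}}{t+1}\cdot(e^{-L/2}-e^{-L})\ge e^{-L}.
\]
Run $\lceil10e^L\rceil$ trials and return the first accepted triple. With probability at least $0.98$, one is accepted and no test errs. Claim~\ref{clm:sound} finishes the proof.
\end{proof}

\section{Extracting a progression}\label{sec:extract}

\begin{theorem}\label{thm:extract}
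Suppose we are given $a_0$, samples from $A$, and an oracle for a gauge satisfying \eqref{eq:fit}. Using $e^{O(L)}\poly(n)$ time and oracle calls, with probability at least $0.98$, we can find a proper coset progression $P$ of rank $O(D)$ and size at most $8e^L|A|$ with the following property. There is $A_1\subseteq A$ with $|A_1|\ge e^{-L}|A|/4$ such that $A_1-A_1$ is covered by $D^{O(D)}$ translates of $P$.
\end{theorem}

In this section $r=\lceil2D\rceil$ and $\gamma=1/120r$. Also $m=\lceil C_1(n+L^2)\rceil$ for a large constant $C_1$, and $\Theta=2^{4m^2}$.

\subsection{A Bohr set for the analysis}

The following lemma adapts the argument of Sanders~\cite{San13} that is also used in~\cite{Rag25}.

\begin{lemma}\label{lem:bohr}
There is $\Gamma\subseteq\widehat G$ such that $\|\xi(x)\|_{\R/\Z}\le\gamma$ for all $\xi\in\Gamma$ and $x\in B(8\delta)$, and such that
\[
\cB=\{x\in G:\|\xi(x)\|_{\R/\Z}\le1/6\text{ for all }\xi\in\Gamma\}
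\]
has at most $8e^L|A|$ elements.
\end{lemma}

\begin{proof}
Put $\rho=8\delta$, $\ell=\lceil2D/\gamma\rceil$ and $k=\lceil D\rceil+2$. Then $k\ell\rho=O(1/D)\le1/2$. Since $(1+\gamma)^\ell\ge e^D$, the first inequality in \eqref{eq:fit} gives $j\in\{1,\dots,\ell\}$ with $|B((j+1)\rho)|\le(1+\gamma)|B(j\rho)|$. Let $\mu$ be uniform on $S=B(j\rho)$, and put $\Gamma=\{\xi:|\widehat\mu(\xi)|\ge1/2\}$.

If $x\in B(\rho)$, then $S$ and $S+x$ both lie in $B((j+1)\rho)$. So $\|\mu-\mu(\cdot+x)\|_1\le2\gamma$. For $\xi\in\Gamma$ this gives $|1-e(\xi(x))|\le4\gamma$, and hence $\|\xi(x)\|_{\R/\Z}\le\gamma$.

The convolution $\mu^{*k}$ is supported in $B(1/2)$, so $\int|\widehat\mu|^{2k}\ge1/|B(1/2)|$. The complement of $\Gamma$ contributes at most $4^{1-k}/|S|\le1/(2|B(1/2)|)$ to this integral. Thus $\Gamma$ has measure at least $1/(2|B(1/2)|)$. The uniform distribution on a finite set $F\subseteq\cB$ has Fourier transform at least $1/2$ in modulus on $\Gamma$. Parseval's identity now gives $|F|\le8|B(1/2)|\le8e^L|A|$.
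\end{proof}

\begin{definition}
A \emph{model} of rank $k$ consists of a subgroup $H\le G$, a homomorphism $\phi\colon\Z^k\to G$ and a Euclidean norm on $\R^k$, subject to the following condition. Each $\xi\in\Gamma$ vanishes on $H$, and there is a linear map $\Lambda_\xi\colon\R^k\to\R$ with
\[
\xi(\phi(c))\equiv\Lambda_\xi(c)\pmod1\quad(c\in\Z^k),\qquad|\Lambda_\xi(c)|\le\|c\|/20\quad(c\in\R^k).
\]
We put $M(\rho)=H+\{\phi(c):c\in\Z^k,\ \|c\|\le\rho\}$.
\end{definition}

In every model $M(2)\subseteq\cB$. In particular, $H$ is finite.

\subsection{Coordinates by repeated doubling}

\begin{lemma}\label{lem:coords}
Using $e^{O(L)}\poly(n)$ time and oracle calls, with probability at least $0.99$, we can find vectors $\psi_1,\dots,\psi_m\in[-1,1]^r$ and a model of rank $m$ with $H=0$ and
\[
\|c\|^2=\frac1{9r}\Bigl(\frac{|c|_2^2}{\Theta^2}+|\psi(c)|_2^2\Bigr),\qquad\psi(c)=\sum_jc_j\psi_j,
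\]
such that $|A\cap(a_0+M(1))|\ge e^{-L}|A|/4$. The $\psi_j$ are dyadic rationals with $5m^2$ bits after the point.
\end{lemma}

\begin{proof}
Choose the oracle's error probability so that, except with probability $10^{-4}$, every estimate below is accurate. Draw $a$ from $A$ and keep $z=a-a_0$ if the estimate of $\nu(z)$ is at most $2\delta$. Let $\mathcal D$ be the law of a kept point. By \eqref{eq:fit}, a draw is kept with probability at least $e^{-L}/2$. So $\mathcal D$ is supported on $A-a_0$ and has atoms at most $2e^L/|A|$. We draw $z_1,\dots,z_m$ from $\mathcal D$ and expand each one before drawing the next.

\emph{The expansion.} All expansions share a list $t_1,t_2,\dots$, which is initially empty. To expand $z$, set $x_0=z$ and repeat the following for $s=0,\dots,T-1$, where $T=5m^2$.
\begin{itemize}
\item Search for signs $\epsilon_{s,i}\in\{-1,0,1\}$ such that the estimate of $\nu(2x_s-\sum_i\epsilon_{s,i}t_i)$ is at most $3\delta$.
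\item If there are none, append $2x_s$ to the list, and let $\epsilon_s$ be the indicator of the new entry.
\item Put $x_{s+1}=2x_s-\sum_i\epsilon_{s,i}t_i$.
\end{itemize}
The coordinate vector of $z$ is $\sum_{s<T}2^{-s-1}\epsilon_s$, padded with zeros.

With accurate estimates, $\nu(x_s)\le4\delta$ and $\nu(t_i)\le8\delta$ throughout. An entry is appended only if it is at $\nu$-distance more than $2\delta$ from every signed sum of earlier entries. So, as in Chang's covering lemma~\cite{Cha02}, the translates of $B(\delta)$ by subset sums of the list are disjoint. If the list had $r$ entries, these translates would lie in $B((8r+1)\delta)\subseteq B(1/2)$, giving the contradiction $2^r\le e^D$. Hence the list stays shorter than $r$, and each search makes at most $3^r$ calls. If an inaccurate estimate makes the list reach length $r$, we set all remaining coordinate vectors to zero.

\emph{The model.} Let $\psi_j$ be the coordinate vector of $z_j$, and put $\phi(c)=\sum_jc_jz_j$. Fix $\xi\in\Gamma$. For $x\in B(8\delta)$, let $\tilde\xi(x)\in[-\gamma,\gamma]$ be the real lift of $\xi(x)$. The number
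\[
\tilde\xi(x_{s+1})-2\tilde\xi(x_s)+\sum_i\epsilon_{s,i}\tilde\xi(t_i)
\]
is an integer of absolute value at most $(r+3)\gamma<1$, so it is zero. Iterating,
\[
\Bigl|\tilde\xi(z_j)-\sum_i\psi_{j,i}\,\tilde\xi(t_i)\Bigr|\le2^{-T}\gamma.
\]
Put $\Lambda_\xi(c)=\sum_jc_j\tilde\xi(z_j)$. Since $2^{-T}\sqrt m\le1/\Theta$,
\[
|\Lambda_\xi(c)|\le\gamma\sqrt r\,|\psi(c)|_2+\gamma|c|_2/\Theta\le6\gamma r\|c\|=\|c\|/20.
\]
So we have a model.

\emph{The overlap with $A$.} We bound the number of mistakes and pass to a fresh sample, as in online learning~\cite{Lit89}. Let $S_j$ be the set of $\phi(c)$ with $c\in\{-1,0,1\}^m$ supported on the first $j$ indices and $|\psi(c)|_\infty\le2$. Then $S_0\subseteq\dots\subseteq S_m\subseteq M(1)\subseteq\cB$. Put $I=\{j:z_j\notin S_{j-1}\}$.

No nonzero $c\in\{-1,0,1\}^I$ has both $\phi(c)=0$ and $|\psi(c)|_\infty\le1$. Indeed, if $j$ is the last index in its support, then $z_j=\phi(e_j-c_jc)\in S_{j-1}$. Now sort the vectors $c\in\{0,1\}^I$ by the unit cube that contains $\psi(c)$. Within one cube the values $\phi(c)$ are distinct, and their differences lie in $\cB$. Since $|A|\le2^n$,
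\[
2^{|I|}\le(2|I|+1)^r\cdot8e^L2^n,
\]
so $|I|=O(n+L^2)$ whenever the estimates are accurate. The point $z_j$ is independent of $S_{j-1}$. For large $C_1$, therefore,
\[
\E\,\mathcal D(G\setminus S_m)\le\frac1m\sum_j\Pr[z_j\notin S_{j-1}]=\frac{\E|I|}m\le10^{-3}.
\]
With probability at least $0.998$ we have $\mathcal D(S_m)\ge1/2$. The bound on the atoms of $\mathcal D$ then gives the overlap.
\end{proof}

\subsection{Reducing the rank}

Call $c\in\Z^k$ \emph{null} if $\Lambda_\xi(c)=0$ for all $\xi\in\Gamma$. Suppose some vectors of a basis of $\Z^k$ are null. We may \emph{remove} them: add their images under $\phi$ to $H$, restrict $\phi$ to the span of the remaining basis vectors, and pass to the quotient norm. Each $\Lambda_\xi$ descends to the quotient with the same bound, and each $\xi\in\Gamma$ vanishes on the new $H$. So the result is a model, and $M(1)$ does not shrink. The quotient norm again has a rational Gram matrix.

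We recognize null vectors without knowing $\Gamma$.

\begin{claim}\label{clm:null}
A vector $c\in\Z^k$ is null if (a) $\|c\|\le2$ and $\phi(c)\in H$, or (b) $\|c\|\le\Theta^{-1/2}$.
\end{claim}

\begin{proof}
In case (a), $\Lambda_\xi(c)$ is an integer of absolute value at most $1/10$. In case (b), note that $|\cB|\le8e^L2^n\le\Theta^{1/2}$. The points $\phi(jc)$ for $0\le j\le|\cB|$ all lie in $\cB$, so two coincide. Thus (a) applies to a positive multiple of $c$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:extract}]
Start from the model of Lemma~\ref{lem:coords}, and put $A_1=A\cap(a_0+M(1))$. Consider the rescaled norm
\[
|c|_*=3\sqrt r\,\Theta\|c\|=\bigl(|c|_2^2+\Theta^2|\psi(c)|_2^2\bigr)^{1/2}.
\]
The map $\psi$ has rank at most $r$ and operator norm at most $\sqrt{rm}$. So $\Z^m$ has covolume at most $(2rm)^{r/2}\Theta^r$ in this norm, and an LLL basis satisfies
\[
\prod_i|b_i|_*\le2^{m^2}(2rm)^{r/2}\Theta^r\le\Theta^{r+1/2}.
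\]
Every factor is at least $1$, so at most $2r+1$ factors exceed $\Theta^{1/2}$. The other basis vectors are null by Claim~\ref{clm:null}(b). Removing them leaves a model of rank $k\le2r+1$.

Next compute the lattice $\{c:\phi(c)\in H\}$ and, if it is nonzero, a shortest nonzero vector in it. If this vector has norm at most $2$, it is null by Claim~\ref{clm:null}(a). Divide it by the greatest common divisor of its entries, extend the result to a basis, and remove it. Repeat while possible. There are at most $k$ rounds, and each multiplies the bit length of the Gram matrix by $k^{O(1)}$. The total time is therefore $k^{O(k)}\poly(m)$.

Finally, take the box $Q$ from Lemma~\ref{lem:box} and output $P=H+\phi(Q)$. Differences of points of $Q$ have norm at most $2$, so $P$ is proper. It lies in $\cB$, so $|P|\le8e^L|A|$. The set $A_1-A_1$ lies in $M(2)$, which is covered by $D^{O(D)}$ translates of $P$. Since $D\log D=O(L)$, the time bound follows.
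\end{proof}

\section{Proof of main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Run the algorithm of Theorem~\ref{thm:gauge}, followed by that of Theorem~\ref{thm:extract}. Both succeed with probability at least $9/10$. All intermediate group elements have bit length $\poly(n,L)$ until the last reduction, so the total time is $e^{O(dJ^6)}\poly(n)$. By \eqref{eq:params},
\[
D=O(\lambda\log K),\qquad D^{O(D)}e^{O(L)}=K^{O(\lambda^3)},\qquad e^{O(dJ^6)}=K^{O(\lambda^6)}.
\]
This gives the running time and the first conclusion. The set $A_1$ lies in a translate of $A_1-A_1$, so the second conclusion follows by pigeonhole.

Suppose $|A+A|\le K|A|$. Choose a maximal family of disjoint translates $a+A_1$ with $a\in A$. They lie in $A+A$, so there are at most $4Ke^L$ of them. By maximality, the corresponding sets $a+A_1-A_1$ cover $A$. Each of these is covered by $D^{O(D)}$ translates of $P$.
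\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:list}]
Sort $A$ to implement the oracles, and compute $P$. Scan $A$, adding $a$ to $T$ whenever $a\notin T+P+P$. Each membership test in $P+P$ is an integer program in $k=\operatorname{rank}P$ variables, which takes time $k^{O(k)}$ times a polynomial~\cite{Kan87}. Since $P=-P$, the set $T$ meets each translate of $P$ at most once.
\end{proof}

\section{Quadratic Goldreich--Levin}\label{sec:qgl}

We prove Theorem~\ref{thm:qgl}. The outline is that of Gowers~\cite{Gow01} and Green and Tao~\cite{GT08}, in the phase-space language of~\cite{CBADG26}. As in~\cite{JT23}, we integrate a bilinear form after lifting it to a larger group.

Let $\cG=G\times\widehat G$, and write its elements as $a=(h(a),\xi_a)$. Put
\[
\beta(a,b)=\xi_a(h(b)),\qquad\omega(a,b)=\beta(a,b)-\beta(b,a),\qquad w(a)=\Bigl|\E_xf(x+h(a))\overline{f(x)}e(-\xi_a(x))\Bigr|^2.
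\]
Parseval's identity gives $\sum_\xi w(x,\xi)\le1$ for each $x$. By definition of the norm, $\|f\|_{U^3}^8=\E_x\sum_\xi w(x,\xi)^2$. We use the parameters \eqref{eq:params} for $K=(2/\varepsilon)^{64}$.

\begin{lemma}\label{lem:phase}
Within the time bound of Theorem~\ref{thm:qgl}, with probability at least $0.85$, we can find a proper coset progression $P\subseteq\cG$ of rank $k=O(D)$ such that, for some $a_1\in\cG$ and $\eta=e^{-O(L)}$,
\[
|P|\le|G|/\eta,\qquad|h(P)|\ge\eta|G|,\qquad\E_{a\in P}w(a_1+a)\ge\eta.
\]
\end{lemma}

\begin{proof}
For $x\in G$, apply Fact~\ref{fact:sft} to $f(\cdot+x)\overline f$ with $\tau=\varepsilon^4/2$ and error $1/(100|G|)$. Let $A$ consist of the pairs $(x,\xi)$ that are found. Running these searches on demand and storing the answers gives a membership oracle and a rejection sampler for one fixed set $A$.

At least an $\varepsilon^8/2$ fraction of $x$ have $\max_\xi w(x,\xi)\ge\varepsilon^8/2$. So with probability $0.99$ we have $\varepsilon^8|G|/2\le|A|\le|G|$ and $w\ge\varepsilon^8/16$ on $A$.

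Expanding the square gives $w(x,\xi)=\E_yF(x,y)e(\xi(y))$, where
\[
F(x,y)=\E_zf(z+x)f(z+y)\overline{f(z)f(z+x+y)}
\]
is symmetric in $x,y$. Fourier inversion therefore gives $w(a)=|G|^{-1}\sum_bw(b)e(\omega(a,b))$. Since $w\le1$ and $\sum_bw(b)\le|G|$, H\"older's inequality yields
\[
\sum_{a\in A}w(a)\le|G|^{-1/4}\Bigl(\sum_b\Bigl|\sum_{a\in A}e(\omega(a,b))\Bigr|^4\Bigr)^{1/4}=\bigl(|G|\,\En(A)\bigr)^{1/4}.
\]
Hence $\En(A)\ge|A|^3/K$. Apply Theorem~\ref{thm:main} in $\cG$, and note that $h$ is injective on $A$.
\end{proof}

We use the following consequence of the definition of $w$ twice. Suppose $\E_aw(a_1+a)\ge\eta$ for some random $a\in\cG$, and let $b\in\cG$ be random and independent of $a$. Bound $w$ by $\sqrt w$, remove the absolute value by a phase depending on $a$, and replace $x$ by $x+h(b)$. This gives $1$-bounded functions $u_x,u_x'$ with
\begin{equation}\label{eq:shift}
\E_x\Bigl|\E_{a,b}u_x(a)\,u_x'(b)\,f\bigl(x+h(a_1)+h(a+b)\bigr)\,e(-\beta(a,b))\Bigr|\ge\eta.
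\end{equation}

Write $P=H+\{\sum_ic_iv_i:|c_i|\le N_i\}$, discarding generators with $N_i=0$, and put $n_i=2N_i+1$. The set $\mathcal Z=\{a\in P-P:h(a)=0\}$ satisfies $|\mathcal Z||h(P)|\le|P+P+P|\le3^k|P|$, so $|\mathcal Z|\le e^{O(L)}$.

Choose $s=O(L)$ uniform points $x_j\in G$, and put $\theta_j(a)=\xi_a(x_j)$. For nonzero $a\in\mathcal Z$, the value $\theta_j(a)$ is uniform on a nontrivial subgroup of $\R/\Z$. It is within $1/10$ of zero with probability at most $1/2$. So for suitable $s$, with probability $0.99$,
\begin{equation}\label{eq:sep}
\text{every nonzero }a\in\mathcal Z\text{ has }\|\theta_j(a)\|_{\R/\Z}>1/10\text{ for some }j.
\end{equation}
Put $r=2k+s$ and $M=r^3$.

\begin{claim}\label{clm:iso}
At least $e^{-O(L\log L)}|G|$ elements $b\in P-P$ satisfy
\[
\omega(H,b)=0,\qquad\|\omega(v_i,b)\|_{\R/\Z}\le\frac1{n_iM}\quad(i\le k),\qquad\|\theta_j(b)\|_{\R/\Z}\le\frac1{10}\quad(j\le s).
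\]
\end{claim}

\begin{proof}
Apply \eqref{eq:shift} with $a$ uniform on $P$ and $b$ uniform on $\cG$, and fix a value of $x$ that attains the bound. Use Cauchy--Schwarz in $b$, which duplicates $a$ into $a,a'$, and substitute $b=z-a-a'$. For fixed $z$, the phase $-\beta(a-a',z-a-a')$ equals $\omega(a,a')$ plus a function of $a$ and a function of $a'$. The arguments $a+b$ and $a'+b$ become $z-a'$ and $z-a$. So there are $1$-bounded $u,u'$ with
\[
\Bigl|\E_{a,a'\in P}u(a)u'(a')e(\omega(a,a'))\Bigr|\ge\eta^2.
\]
Two more applications of Cauchy--Schwarz give
\begin{equation}\label{eq:bias}
\E_{b,b'\in P}\Bigl|\E_{a\in P}e(\omega(a,b-b'))\Bigr|^2\ge\eta^8.
\end{equation}

Since $P$ is proper, the inner average factors. It vanishes unless $\omega(H,b-b')=0$, and in that case its square is at most $\prod_i\min\{1,(2n_i\|\omega(v_i,b-b')\|_{\R/\Z})^{-2}\}$. For each $i$, cut $\R/\Z$ into $n_iM$ equal arcs. Define the class of $b\in P$ by the character $\omega(\cdot,b)$ on $H$ and by the arcs containing the values $\omega(v_i,b)$.

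If the $i$th arcs of $b$ and $b'$ are $\ell\ge2$ positions apart, then the $i$th factor is at most $\min\{1,M^2/(\ell-1)^2\}$. These bounds sum to $O(M)$ over all positions. The left side of \eqref{eq:bias} is thus at most $O(M)^k$ times the largest density of a class in $P$. Split a largest class into $10^s$ parts according to the arcs of length $1/10$ containing the $\theta_j(b)$. Take a largest part and subtract one of its members. This gives $\eta^8O(M)^{-k}10^{-s}|P|$ suitable elements, and $|P|\ge\eta|G|$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:qgl}]
\emph{A smaller progression.} Let $\Pi$ be the group of triples $(g,c,y)\in H\times\Z^k\times\R^{k+s}$ for which $b=g+\sum_ic_iv_i$ satisfies
\[
\omega(H,b)=0,\qquad y_i\equiv\omega(v_i,b),\qquad y_{k+j}\equiv\theta_j(b)\pmod1.
\]
We pull back $h,\beta,\omega$ to $\Pi$ along the map $(g,c,y)\mapsto b$. The projection to $(c,y)\in\R^r$ has finite kernel $H'$, and its image is a rational lattice of rank $r$. We can compute a decomposition $\Pi=H'\times\Z^r$. Let $\mathcal C\subseteq\Pi$ be defined by
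\[
|c_i|\le2N_i,\qquad|y_i|\le1/(n_iM),\qquad|y_{k+j}|\le1/10.
\]
By Claim~\ref{clm:iso}, $|\mathcal C|\ge e^{-O(L\log L)}|G|$. Also, zero is the only element of $\mathcal C$ on which $h$ vanishes. Indeed, for such an element \eqref{eq:sep} forces $b=0$, properness of $P$ forces $g=0$ and $c=0$, and then $y=0$.

Rescale the coordinates so that $\mathcal C$ is defined by the cube $[-4,4]^r$, and apply Lemma~\ref{lem:box} to the Euclidean norm. We obtain a basis $g_1,\dots,g_r$ of $\Z^r$ and lengths $N_i'$. Put
\[
P_j=H'\times\Bigl\{\sum_ia_ig_i:|a_i|\le jN_i'\Bigr\}.
\]
Then $P_4\subseteq\mathcal C$ and $|P_1|\ge r^{-O(r)}|\mathcal C|$. Since $P_2-P_2=P_4$, the map $h$ is injective on $P_2$. So $h(P_2)$ is a proper coset progression in $G$ of rank $r=O(L)$ and size at least $e^{-O(L\log L)}|G|$. This is the progression we output.

\emph{The quadratic part.} On $\Pi$, the form $\omega$ is the reduction modulo $1$ of the real bilinear form
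\[
\tilde\omega\bigl((g,c,y),(g',c',y')\bigr)=\sum_{i\le k}c_iy_i'.
\]
This form vanishes when either argument is in $H'$, and $|\tilde\omega|\le k/M$ on $\mathcal C\times\mathcal C$. Writing $a_i,b_j$ for coordinates in the basis $(g_i)$, put $\sigma(a,b)=\sum_{i>j}\tilde\omega(g_i,g_j)a_ib_j$. Since $N_i'g_i\in\mathcal C$,
\begin{equation}\label{eq:small}
\sum_{i>j}|\tilde\omega(g_i,g_j)|N_i'N_j'\le r^2k/M\le1.
\end{equation}
By construction, $\beta-\sigma$ is symmetric modulo $1$.

Extend the $g_i$ by cyclic generators of $H'$. Let $o_i$ be the order of the $i$th generator, with $o_i=0$ if the order is infinite. Let $B_{ij}$ be rational representatives of the values of $\beta-\sigma$ on pairs of generators. Define
\[
q_0(a)=\sum_{i<j}B_{ij}a_ia_j+\sum_iB_{ii}\frac{a_i(a_i-o_i)}2\pmod1.
\]
This is well defined on $\Pi$ because $o_iB_{ij}\in\Z$. It satisfies $q_0(a+b)-q_0(a)-q_0(b)\equiv\beta(a,b)-\sigma(a,b)$.

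\emph{The linear part.} The image of $P_1$ in $\cG$ lies in $P-P$, and $|P+P+P|\le3^k|P|$. Averaging over translates gives $a_2\in\cG$ with $\E_{a\in P_1}w(a_2+a)\ge\eta'=3^{-k}\eta$. Apply \eqref{eq:shift} with $a,b$ uniform on $P_1$, and substitute
\[
e(-\beta(a,b))=e(-q_0(a+b))\,e(q_0(a))\,e(q_0(b))\,e(-\sigma(a,b)).
\]
By \eqref{eq:small}, the Taylor series of $e(-\sigma(a,b))$ on $P_1\times P_1$ is a combination of products of a $1$-bounded function of $a$ and a $1$-bounded function of $b$. Its coefficients have total modulus at most $e^{2\pi}$.

Put $F_y(a)=f(y+h(a))e(-q_0(a))$ for $a\in P_2$. It follows that, for at least an $\eta'/2$ fraction of $y\in G$, there are $1$-bounded $u,u'$ with
\[
\Bigl|\E_{a,b\in P_1}u(a)u'(b)F_y(a+b)\Bigr|\ge e^{-2\pi}\eta'/2.
\]
Reducing coordinates identifies $P_2$ with the finite group $H'\times\prod_i\Z/(4N_i'+1)\Z$, and respects sums of two elements of $P_1$. By Parseval's identity, the left side is at most $(|P_2|/|P_1|)\max|\widehat{F_y}|\le2^r\max|\widehat{F_y}|$. So for these $y$ the function $F_y$ has a Fourier coefficient of modulus at least $e^{-O(L)}$.

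Try $O(1/\eta')$ random values of $y$, applying Fact~\ref{fact:sft} to each. With probability $0.99$ we find $y$ and a character $\chi$ with $|\widehat{F_y}(\chi)|\ge e^{-O(L)}$. Output $y$ and $q=q_0+\chi$. The total failure probability is less than $1/3$, and $L=O(\lambda^3\log(1/\varepsilon))$ gives the stated bounds.
\end{proof}

\end{document}
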